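\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\DB}{\underline{\Omega}^0}
\newcommand{\fm}{{\mathfrak m}}

\title{Bivariant motivic Hodge-Chern classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Hodge filtration is flat in every locally acyclic family of mixed Hodge modules over a seminormal base, and that it is compatible with direct images and tensor products. As a consequence the motivic Hodge-Chern and Hirzebruch class transformations extend to Grothendieck transformations in the sense of Fulton-MacPherson, with singular fibers and singular base allowed at the same time. Another consequence is a topological criterion for flatness: a topologically locally trivial morphism from a Du Bois variety onto a seminormal variety is flat, with Du Bois base and Du Bois fibers.
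\end{abstract}

\maketitle

\section{Introduction}
All schemes in this paper are quasi-projective over $\bb{C}$, a variety is a reduced scheme, and points are closed points. Using Saito's mixed Hodge modules \cite{Sa1,Sa2}, Brasselet, Sch\"urmann and Yokura \cite{BSY} defined the {\em motivic Hodge-Chern class transformation}
$$MHC_y: K_0(MHM(X))\to G_0(X)[y^{\pm1}],\quad [M]\mapsto \sum_p\,[gr^F_{-p}DR(M)]\cdot(-y)^p\:.$$
Its renormalized Todd class is the {\em Hirzebruch class transformation} $MHT_{y*}$. The known calculus of these classes \cite{BSY,Sch1,Sch2} includes
\begin{enumerate}
\item compatibility with proper push down and exterior products,
\item a Riemann-Roch formula for smooth pullback,
\item Atiyah-Meyer formulae for twisting by a variation of Hodge structures,
\item Sch\"urmann's {\em specialization formula}
\begin{equation}\label{spec}
(1+y)\cdot MHC_y(\Psi_fK)=i^!MHC_y(K)
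\end{equation}
for the (unshifted) nearby cycles along a hypersurface $i:\{f=0\}\to X$.
\end{enumerate}

In the framework of Fulton-MacPherson \cite{FM} such rules should come from a {\em Grothendieck transformation}. This attaches classes to morphisms $X\to S$ and commutes with products, proper push down and base change. For the Todd class it is constructed in \cite{FM}, and for the Chern class by Brasselet \cite{Br}. Sch\"urmann-Yokura \cite{SY} constructed a bivariant motivic Chern class on a group generated by proper morphisms $V\to X$ with $V$ {\em smooth over $S$}. That construction does not assign a class to a singular family without a simultaneous resolution, nor to a Hodge module. Our aim is a bivariant version of $MHC_y$ itself.\\

Let us first look at (\ref{spec}) when there are no vanishing cycles, so that $\Psi_fK$ is the restriction of $K$ to the fiber. The factor $1+y$ is the total lambda class $\Lambda_y$ of the cotangent bundle of the line. So the formula says that the relative class
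$$MHC_y(K)\,/\,\Lambda_y(f^*\Omega^1_{\bb{A}^1})$$
restricts to the class of the fiber. This division makes sense over any smooth base, but not over a singular one. And singular bases cannot be avoided. They occur as equisingular strata \cite{Lu}, and in a composition $X\to Y\to Z$ the singular total space of one family is the base of the other.

For $f:X\to S$, $K\in D^bMHM(X)$ and $T\to S$, we write $f_T:X_T\to T$ for the base change and $K_T$ for the $*$-pullback of $K$.

\begin{defi}
$K$ is {\em locally acyclic} over $S$ if the vanishing cycles $\Phi_{h\circ f_T}(K_T)$ are zero for every morphism $T\to S$ from a smooth variety and every function $h$ on $T$ without critical points. It is a {\em family of mixed Hodge modules}, or just a {\em family}, if in addition $K_s\in MHM(X_s)$ for all $s\in S$.
\end{defi}

Local acyclicity is a topological condition on the underlying constructible complex. For example $\bb{Q}^H_X$ is locally acyclic if $f$ is topologically a product projection near every point of $X$. Over a point every $K$ is locally acyclic.

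Let $\bb{M}(X\to S)$ be the Grothendieck group of the triangulated category of locally acyclic complexes. Let $\bb{K}(X\to S)$ be the Grothendieck group of coherent $\cO_X$-modules which are {\em flat} over $S$. Both are bivariant theories, with pullback for all fiber squares and with products given by $(-)\otimes f^*(-)$. The group $\bb{K}(X\to S)$ maps to the group $K_{alg}(X\to S)$ of $f$-perfect complexes used in \cite{FM}. Here is our main result.

\begin{thm}\label{main}
For every morphism $f:X\to S$ from a scheme to a seminormal variety there is a homomorphism
$$MHC_y:\bb{M}(X\to S)\to\bb{K}(X\to S)[y^{\pm1}],\quad [K]\mapsto MHC_y(K/S)\:,$$
with the following properties.
\begin{enumerate}
\item If $g:S'\to S$ is any morphism of seminormal varieties, then
$$MHC_y(K_{S'}/S')=g^*MHC_y(K/S)\:.$$
\item If $h:X\to Y$ is a proper morphism over $S$, then
$$MHC_y(h_*K/S)=h_*MHC_y(K/S)\:.$$
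\item If $S\to Z$ is a morphism of seminormal varieties and $L\in D^bMHM(S)$ is locally acyclic over $Z$, then
$$MHC_y(K\otimes f^*L/Z)=MHC_y(K/S)\bullet MHC_y(L/Z)\:.$$
\item For $S$ a point it is the transformation of \cite{BSY}. For $f$ smooth,
$$MHC_y(\bb{Q}^H_X/S)=\Lambda_y(\Omega^1_{X/S}):=\sum_k\,[\Omega^k_{X/S}]\cdot y^k\:.$$
\end{enumerate}
\end{thm}

By (2) and (4) this recovers the classes of \cite{SY} over seminormal complex varieties. For $S$ smooth and $L=\bb{Q}^H_S$, (3) identifies the image of $MHC_y(K/S)$ in $G_0(X)[y^{\pm1}]$ with the quotient considered above. So (1) extends the case of (\ref{spec}) without vanishing cycles from the line to all seminormal bases. We do not treat correction terms for non-zero vanishing cycles.

\begin{rem}
Seminormality is needed. The normalization $X\to S$ of a cuspidal curve is a homeomorphism, but $\bb{K}(X\to S)=0$. Moreover, the class is not determined by the pullback of $K$ to a resolution of $S$, nor by $[K]\in K_0(MHM(X))$. On a nodal cubic $X=S$, the rank one variations with monodromy $\lambda\in\bb{Q}^*$ agree in both respects, whereas their classes are distinct line bundles in $Pic^0(S)=\bb{C}^*$.
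\end{rem}

In the bivariant homology $\bb{H}^*$ of \cite{FM}, with rational coefficients, no condition on the base remains. Let $\tau:K_{alg}\to\bb{H}^{2*}$ be the Riemann-Roch transformation. We define $MHT_y$ as $\tau\circ MHC_y$, computed after seminormalization and multiplied by $(1+y)^i$ on $\bb{H}^{2i}$, where $i$ may be negative.

\begin{cor}\label{hom}
On the category of all varieties, $MHT_y$ is a Grothendieck transformation
$$MHT_y:\bb{M}(X\to S)\to\bb{H}^{2*}(X\to S)[y^{\pm1}]$$
extending $MHT_{y*}$. In particular it has no pole at $y=-1$. Its value there depends only on the constructible function $x\mapsto\chi(K_x)$, and over a point it is the rational MacPherson Chern class of this function.
\end{cor}

At $y=1$ and over a point one gets $L$-classes by a theorem of Tan \cite{Ta}. We do not study the bivariant meaning of that value. The source of all these statements is the following result about the filtered $\cD$-modules themselves.

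\begin{thm}\label{flat}
Let $S$ be a seminormal variety, $P$ a projective manifold, $U\subset P\times S$ open and $X\subset U$ closed. To a family $K$ on $X\to S$ is attached a filtered $\cD_{U/S}$-module $(\cM_S,F)$ such that
\begin{enumerate}
\item every $gr^F_p\cM_S$ is a coherent $\cO_X$-module, flat over $S$,
\item the restriction of $(\cM_S,F)$ to a fiber $U_s$ is the filtered $\cD$-module underlying $K_s$.
\end{enumerate}
Its formation commutes with every base change between seminormal varieties.
\end{thm}

For smooth $S$ this is Saito's theory of non-characteristic restriction. The point is the passage to singular $S$. It has an application whose statement mentions no Hodge modules. Recall that a variety $Y$ is {\em Du Bois} if $\cO_Y\to\DB_Y$ is a quasi-isomorphism. Varieties with rational or log canonical singularities are examples.

\begin{thm}\label{DB}
Let $f:X\to S$ be a surjective morphism of seminormal varieties with $\bb{Q}_X$ locally acyclic, for example a topological fiber bundle. Then $X$ is Du Bois if and only if $S$ and the seminormalizations of all fibers are Du Bois. In this case $f$ is flat, its scheme theoretic fibers are reduced and Du Bois, and $MHC_0(\bb{Q}^H_X/S)$ maps to $[\cO_X]\in K_{alg}(X\to S)$.
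\end{thm}

\begin{rem}
Normality of $X$ is not enough for flatness. Let $C$ be a smooth projective curve of genus $g\geq3$, $S=Pic^{2g-2}(C)$, and ${\mathcal L}$ a Poincar\'e bundle. The family of cones $Spec\bigoplus_{m\geq 0} pr_*{\mathcal L}^m\to S$ is a topological fiber bundle with normal total space. But $pr_*{\mathcal L}$ is a second syzygy of a non-zero module of finite length, so it is not locally free.
\end{rem}

Relative Du Bois complexes have recently been studied in \cite{Di,KN}, to our knowledge over smooth bases. In the \'etale setting, locally acyclic complexes over general bases carry a bivariant class of degree zero by Lu-Zheng \cite{LZ} and a relative perverse truncation by Hansen-Scholze \cite{HS}. In the next section we prove a Hodge module counterpart of the latter, which reduces everything to families. Section 3 constructs $\cM_S$ from a $\cD$-module on an ambient manifold and descends its filtration from a resolution of $S$. Since classes in $\bb{K}$ are not detected on a resolution, we also prove there the formulae for direct images and tensor products at the level of sheaves. The last two sections deduce the remaining results.

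\section{Local acyclicity for mixed Hodge modules}
We use left $\cD$-modules with the conventions of \cite{Sch1}, so that $\bb{Q}^H_U[\dim U]$ corresponds to $\cO_U=gr^F_0\cO_U$ on a manifold $U$. Filtrations are increasing, exhaustive and bounded below. For $U\to S$ smooth, the relative de Rham complex is filtered by
$$F_aDR_{U/S}(\cM)=[\cdots\to\Omega^k_{U/S}\otimes F_{a+k}\cM\to\cdots]\:,$$
with the forms of top degree in degree zero. Truncations and cohomology objects $H^j$ in $D^bMHM$ refer to the perverse t-structure. We need the following facts from \cite{Sa1,Sa2}.
\begin{enumerate}
\item[(h1)] The six operations on $D^bMHM$ commute with the functor to constructible complexes, which is t-exact and conservative. On manifolds, passage to the underlying complex of $\cD$-modules respects $\boxtimes$, $h_*$, $g^!$ and the canonical isomorphisms between their composites. Here $g^!$ becomes $Lg^*$ shifted by the relative dimension.
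\item[(h2)] Morphisms of mixed Hodge modules are strict for $F$. An exterior product carries the convolution of the two filtrations. A function vanishing on the support annihilates $gr^F$ (\cite[lem.3.2.6]{Sa1}).
\item[(h3)] The direct image under a closed embedding of manifolds of codimension $c$ is locally $\bigoplus_\nu\partial^\nu\cM$, with $F_p=\bigoplus_\nu\partial^\nu F_{p-|\nu|-c}\cM$. For a projection $pr:P\times V\to V$ of manifolds with $P$ projective, $R^jpr_*F_aDR_{P\times V/V}(\cM)$ maps isomorphically onto $F_a$ of the module underlying $H^jpr_*M$ (\cite[thm.2.14]{Sa2}).
\item[(h4)] Hodge modules are strictly specializable. For the $V$-filtration along a smooth hypersurface $\{h=0\}$, the map $h:F_pV_\alpha\cM\to F_pV_{\alpha-1}\cM$ is bijective for $\alpha<0$. The nearby cycles are $\bigoplus_{-1\leq\alpha<0}gr^V_\alpha\cM$ with the induced filtration.
\end{enumerate}

A {\em frame} for $f:X\to S$ is a closed embedding of $X$, over $S$, into an open subset $U\subset P\times S$, with $P$ a connected projective manifold. We put $n=\dim P$ and view complexes on $X$ as complexes on $U$. Disconnected manifolds are treated one component at a time.

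Local acyclicity is preserved by base change and cones, and by proper direct images over $S$ because these commute with vanishing cycles.

\begin{lem}\label{ss}
Let $S$ be smooth. Then $K$ is locally acyclic if and only if its microsupport $SS(K)\subset T^*U$ contains no non-zero covector pulled back from $S$. In this case all $H^jK$ are locally acyclic.
\end{lem}
\begin{proof}
By a theorem of Massey \cite[\S2]{Ma}, a point $x$ lies in the support of $\Phi_{u-u(x)}K$ if and only if $du(x)\in SS(K)$. So the condition is necessary. If it holds, then for $T\to S$ with $T$ smooth the map $U_T\to U$ is non-characteristic. By \cite[prop.5.4.13]{KS} the condition holds for $K_T$, which gives local acyclicity. Finally $SS(K)=\bigcup_jSS(H^jK)$.
\end{proof}

\begin{lem}\label{exch}
Let $K$ be locally acyclic over a variety $S$, and $N\in D^bMHM(S)$.
\begin{enumerate}
\item For every $g:T\to S$, with base change $g_X:X_T\to X$, the canonical map $K_T\otimes f_T^*g^!N\to g_X^!(K\otimes f^*N)$ is an isomorphism.
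\item If $N$ is locally acyclic for a morphism $S\to Z$, then so is $K\otimes f^*N$.
\end{enumerate}
\end{lem}
\begin{proof}
Both assertions can be checked on constructible complexes. We claim that for every closed semialgebraic $W\subset S$ the map
$$K\otimes f^*R\Gamma_WN\to R\Gamma_{f^{-1}W}(K\otimes f^*N)$$
is an isomorphism. The category $D^b_c(S)$ is generated by proper direct images from manifolds, and both sides commute with such direct images. So we may take $S$ smooth. Let $\kappa:U\to S$ be the projection and $K^\vee=R{\mathcal H}om(K,\bb{Q}_U)$. By lemma \ref{ss} and \cite[prop.5.4.14]{KS},
$$K\otimes\kappa^*N'\simeq R{\mathcal H}om(K^\vee,\kappa^*N')$$
for every bounded sheaf complex $N'$ on $S$. The right side commutes with local cohomology, which proves the claim.

The claim gives (1) for closed embeddings. For smooth $g$ it is clear, and any $g$ is a composite of these two types. For $W=\{Re\,u\geq0\}$, with $u$ a function on $S$, the claim gives $\Phi_{u\circ f}(K\otimes f^*N)\simeq K\otimes f^*\Phi_uN$. Applying this after a base change of $Z$ gives (2).
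\end{proof}

Over a smooth base, flatness comes from strict specializability (compare \cite[lem.2.25]{Sa2}).

\begin{lem}\label{smooth}
Let $S$ be smooth of dimension $d$, and let $M\in MHM(X)$ be locally acyclic, with filtered $\cD_U$-module $(\cM,F)$.
\begin{enumerate}
\item $gr^F\cM$ is flat over $S$ and finitely generated over $Sym\,T_{U/S}$.
\item $M_s[-d]\simeq i_s^!M(d)[d]$ is a mixed Hodge module, and the Hodge filtration on its $\cD$-module $\cM\otimes\bb{C}(s)$ is the induced one.
\item For $N\in MHM(S)$ with filtered module $(\cN,F)$, the complex $M[-d]\otimes f^*N$ is a mixed Hodge module. Its filtered module is $\cM\otimes_{\cO_S}\cN$ with the convolution filtration.
\end{enumerate}
\end{lem}
\begin{proof}
Let $i:\{h=0\}\to U$ be a smooth non-characteristic hypersurface for a mixed Hodge module $M$. Its vanishing cycles are zero, so $V_{-1}\cM=\cM$ and $V_{<-1}\cM=V_{-2}\cM=h\cM$. By (h4), $h$ is injective on $\cM$ and $hF_p\cM=F_p\cM\cap h\cM$. Hence $h$ is injective on $gr^F\cM$. Moreover $i^!M(1)[1]$ is the nearby cycle module, which is $\cM/h\cM$ with the induced filtration. By induction, local coordinates cutting out a non-characteristic submanifold of codimension $d$ form a regular sequence on each $gr^F_p\cM$, and $i^!M(d)[d]$ is given by the filtered restriction.

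By lemma \ref{ss} this applies to the fibers $U_s\subset U$, which gives flatness and (2). It also applies to $M\boxtimes N$ and the graph $U\subset U\times S$, which gives (3). In both cases lemma \ref{exch} compares $i^!$ with $i^*$. Finally the cone $SS(M)$ meets the kernel of $T^*U\to T^*(U/S)$ only in the zero section, so it is finite over $T^*(U/S)$.
\end{proof}

\begin{lem}\label{trunc}
A locally acyclic complex $K$ over a variety $S$ is a finite successive extension, in increasing order of $j$, of complexes $K^j[-j]$, where $K^j$ is a family with fibers $H^j(K_s)$.
\end{lem}
\begin{proof}
Call a morphism $A\to K$ a {\em truncation} if it identifies $A_s$ with $\tau_{\leq0}K_s$ for all $s$. This notion is stable under base change. If $S$ is smooth of dimension $d$, then $\tau_{\leq d}K$ is a truncation by lemmas \ref{ss} and \ref{smooth}. Any other truncation lies in $D^{\leq d}$, by counting dimensions of supports. So it maps to $\tau_{\leq d}K$, isomorphically on all fibers. It follows that over any base a truncation is locally acyclic. The degrees of the $K_s$ are uniformly bounded, so it suffices to show that a truncation exists.

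First, $Hom(A,B)=0$ if all $A_s$ lie in $D^{\leq0}$, $B$ is locally acyclic, and all $B_s$ lie in $D^{>0}$. Indeed, stratify the base $S$ by manifolds $i:R\to S$ on which $i^!\bb{Q}_S$ has locally constant cohomology sheaves. These lie in degrees $\geq0$. Then $A_R\in D^{\leq\dim R}$, whereas by lemma \ref{exch}
$$i_X^!B=B_R\otimes f_R^*i^!\bb{Q}^H_S\in D^{>\dim R}\:.$$

Now use induction on $\dim S$. Let $\pi:T\to S$ be a resolution which is an isomorphism outside a closed subset $W$ of smaller dimension, and let $E=\pi^{-1}W$. Choose truncations $A'\to K_T$ and $A''\to K_W$. By the vanishing just proved, $A''_E\to K_E$ factors through $A'_E$. Omitting the direct images to $X$, we complete the resulting square to a morphism of distinguished triangles
$$\begin{array}{ccccc}
A&\to&A'\oplus A''&\to&A'_E\\
\downarrow&&\downarrow&&\downarrow\\
K&\to&K_T\oplus K_W&\to&K_E\:.
\end{array}$$
Over $S\setminus W$ the left arrow is identified with $A'\to K_T$. Over $W$ it is identified with $A''\to K_W$, by proper base change. So it is a truncation.
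\end{proof}

\section{Flatness for $\cD$-modules}
Fix a frame $X\subset U$ over a variety $S$. Choose a closed embedding of $S$ into a manifold $Q$ of dimension $q$, and an open $\tilde U\subset P\times Q$ with $\tilde U\cap(P\times S)=U$. Let $\omega_S\in D^bMHM(S)$ be the dualizing object. For a locally acyclic $K$ let
$$\cK:=\text{the complex of $\cD_{\tilde U}$-modules underlying }K\otimes f^*\omega_S(-q)[-q]\:.$$

Let $g:(Q',S')\to(Q,S)$ be a morphism of such pairs, and let $\cK'$ belong to $K_{S'}$. Lemma \ref{exch} and (h1) give
\begin{equation}\label{bc}
\cK'\simeq R\Gamma_{S'}Lg^*\cK\:,
\end{equation}
compatibly with composition, where $R\Gamma_{S'}$ is algebraic local cohomology. It can be omitted after tensoring with a quasi-coherent sheaf supported on $S'$. In particular, for a morphism $T\to S$ from a manifold, $\cK\otimes^L_{\cO_Q}\cO_T$ underlies $K_T[\dim T]$.

Next let $N\in D^bMHM(S)$ have the underlying complex $\cN$ on $Q$. Apply lemma \ref{exch} to $X\times S\to S\times S$, the object $\omega_S\boxtimes N$ and the diagonal. This shows that
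\begin{equation}\label{tens}
\cK\otimes^L_{\cO_Q}\cN\quad\text{underlies}\quad K\otimes f^*N\:.
\end{equation}

\begin{prop}\label{exact}
Let $K$ be a family. For every quasi-coherent $\cO_Q$-module $\cE$ supported on $S$, the complex $\cK\otimes^L_{\cO_Q}\cE$ has cohomology only in degree zero.
\end{prop}
\begin{proof}
We may take $Q$ and $\tilde U$ affine. By direct limits and d\'evissage it suffices to treat the coordinate ring $A$ of an irreducible closed subvariety $Z\subset S$. By noetherian induction the assertion holds for sheaves supported on proper closed subsets of $Z$. Put $C=\cK\otimes^LA$.

Over the smooth locus of $Z$ the complex $C$ underlies a single Hodge module, by lemmas \ref{ss} and \ref{smooth}. So $H^b(C)$ is a torsion $A$-module for $b\neq0$. For $0\neq a\in A$ the cone of $a:C\to C$ lies in degree zero. Hence $a$ is injective on $H^b(C)$ for $b<0$ and surjective for $b>0$. This settles $b<0$. For $b>0$ it is enough to find one non-zero element of $A$ which annihilates $H^b(C)$.

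Let $\pi:T\to Z$ be a resolution, $\cM_T$ the module underlying $K_T[\dim T]$, and $E$ the cone of $\cO_Z\to R\pi_*\cO_T$. The projection formula and the induction hypothesis give an exact sequence
$$H^0(\cK\otimes^LH^{b-1}E)\to H^b(C)\to H^b(U_T,\cM_T)\:.$$
The first term is annihilated by a non-zero element, because $H^{b-1}E$ is a coherent torsion module. The last term is torsion. It is also finitely generated over the ring of relative differential operators of $U_Z\to Z$. Indeed, it has a filtration whose graded module is a subquotient of $H^b(U_T,gr^F\cM_T)$. The latter is finite over $Sym\,T_{U_Z/Z}$, by lemma \ref{smooth} and properness of $\pi$. Since $A$ is central in the ring of relative differential operators, one non-zero element annihilates the last term as well.
\end{proof}

We write $\cK\otimes\cE$ for the resulting {\em exact} functor of $\cE$, and put
$$\cM_S=\cM_S(K):=\cK\otimes\cO_S\:.$$
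This is a $\cD_{U/S}$-module, flat over $S$. By (\ref{bc}) it is independent of $Q$ (compare two choices with their product) and commutes with base change. In particular its fiber $\cM_s$ underlies $K_s$ and so has a Hodge filtration. By (\ref{tens}) the functor $N\mapsto K\otimes f^*N$ is t-exact.

A {\em flat Hodge filtration} on $\cM_S$ is a filtration by $\cO_U$-submodules, with coherent $S$-flat graded pieces, which induces the Hodge filtration on every fiber. We use three standard criteria for a coherent $\cO_U$-module $\cG$ which is flat over the variety $S$.
\begin{enumerate}
\item[(f1)] A section of $\cG$ vanishing on all fibers is zero.
\item[(f2)] If $\cF$ is coherent and $\cF\to\cG$ is injective on all fibers, it is injective with flat cokernel. If it is bijective on all fibers, it is bijective.
\item[(f3)] A bounded complex of such modules is exact if and only if it is exact on all fibers.
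\end{enumerate}
The first follows from generic freeness, since $S$ is reduced and the associated points of $\cG$ lie over generic points of $S$. The others follow from the local criterion for flatness and Nakayama's lemma. Note that (f1) extends to filtered modules with coherent flat graded pieces, such as $\cM_S/F_p\cM_S$. So a flat Hodge filtration is {\em unique}: $F_p\cM_S$ consists of the sections which lie in $F_p\cM_s$ for all $s$. It is therefore compatible with the order filtration of $\cD_{U/S}$. Its pullback to any variety is again a flat Hodge filtration. By (f1) and (h2) its graded pieces are $\cO_X$-modules.

\begin{proof}[Proof of theorem \ref{flat}]
It remains to show that a flat Hodge filtration exists when $S$ is seminormal. By uniqueness we may take $S=Spec\,A$ and $U$ affine. Let $T\to S$ be a resolution and $T'=(T\times_ST)_{red}$. Seminormality says that
\begin{equation}\label{sn}
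A=\ker\bigl(\Gamma(\cO_T)\rightrightarrows\Gamma(\cO_{T'})\bigr)\:,
\end{equation}
since the spectrum of the right side is reduced, finite and bijective over $S$. Tensoring with the flat module $M=\Gamma(\cM_S)$ gives the same description of $M$ in terms of $\Gamma(\cM_T)$ and $\Gamma(\cM_{T'})$.

By lemma \ref{smooth}, $\cM_T$ has a flat Hodge filtration. Its two pullbacks to $T'$ agree by uniqueness. Put
$$F_pM:=\ker\bigl(\Gamma(F_p\cM_T)\rightrightarrows\Gamma(F_p\cM_{T'})\bigr)=M\cap\Gamma(F_p\cM_T)\:.$$
This is a filtration of $M$. Its terms are finite over $\Gamma(\cO_U)$ because $U_T\to U$ is proper.

Fix $p$ and a point $s$ with maximal ideal $\fm$. Let $E=\Gamma(F_p\cM_s)\subset M/\fm M$. Then $F_pM$ maps into $E$. Choose a linear retraction $M/\fm M\to E$. As $M/\fm^rM$ is free over $A/\fm^r$, it lifts to a compatible system of $A$-linear maps
$$\rho_r:M/\fm^rM\to E\otimes_{\bb{C}}A/\fm^r\:.$$
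Let $T_r$ and $T'_r$ be the subschemes defined by $\fm^r$. Then $\rho_r$ induces a map of flat $\cO_{T_r}$-modules
$$F_p\cM_T\otimes\cO_{T_r}\to E\otimes_{\bb{C}}\cO_{T_r}\:,$$
where we omit the direct image under the affine morphism $U_T\to T$. Over $(T_r)_{red}$ the filtration is the constant one, by uniqueness. So this map is bijective modulo a nilpotent ideal, and hence bijective by flatness. The same then holds over $T'_r$.

Take global sections over $T_r$ and $T'_r$ and form the difference kernels. By the theorem on formal functions (in the form \cite[4.1.7]{EGA}), the Artin-Rees lemma and (\ref{sn}), the maps
$$\rho_r:F_pM/\fm^rF_pM\to E\otimes_{\bb{C}}A/\fm^r$$
form an isomorphism of pro-systems. After tensoring with $A/\fm^k$ both systems are eventually constant. So every $\rho_k$ is bijective. By the local criterion $F_pM$ is flat over $A$, and the case $k=1$ shows that its fiber maps isomorphically onto $E$. Finally (f2), applied to $F_{p-1}M\to F_pM$, shows that the graded pieces are flat.
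\end{proof}

Next we consider direct images. Let $S$ be seminormal and $h:X\to Y$ proper over $S$. Take a frame $Y\subset V$ and a closed embedding $X\subset U:=P'\times V$ over $h$, with $P'$ a projective manifold. Let $K$ be a family on $X$, and let $L^j$ be the families attached to $h_*K$ by lemma \ref{trunc}.

\begin{prop}\label{push}
For all $a$ and $j$,
$$R^jpr_*\,gr^F_aDR_{U/V}(\cM_S(K))\simeq gr^F_a\cM_S(L^j)\:.$$
\end{prop}
\begin{proof}
The $\cD$-module direct image along $P'$ is $\cO_Q$-linear and commutes with $\otimes^L_{\cO_Q}\cO_S$. So $R^jpr_*DR_{U/V}(\cM_S(K))=\cM_S(L^j)$. The complex $B=Rpr_*F_aDR_{U/V}(\cM_S(K))$ has bounded coherent cohomology and commutes with derived restriction to fibers. We show by descending induction on $j$ that $\cH^jB$ maps isomorphically onto $F_a\cM_S(L^j)$.

The higher cohomology sheaves of $B$ are flat by induction, so $\cH^jB$ commutes with restriction to fibers. By (h3), each of its fibers maps isomorphically onto $F_a\cM_s(L^j)$. Hence $\cH^jB$ maps into $F_a\cM_S(L^j)$ by (f1), and isomorphically by (f2). Passing to the cone of $F_{a-1}\to F_a$ gives the assertion.
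\end{proof}

We come to tensor products. The difficulty is that $K$ need not extend to a family over a neighborhood of $S$ in $Q$, so there is no filtration over $Q$ with which to form a convolution. We use instead a second filtration $G$.

Let $K$ be a family over any variety $S$ for which $\cM_S$ has a flat Hodge filtration. Let $(\cN,F)$ be a filtered quasi-coherent $\cO_Q$-module whose graded pieces are $\cO_S$-modules. By proposition \ref{exact}, $G_b:=\cK\otimes F_b\cN$ is a filtration of $\cK\otimes\cN$ with
$$gr^G_b(\cK\otimes\cN)=\cM_S\otimes_{\cO_S}gr^F_b\cN\:.$$

\begin{defi}
A filtration $F$ of $\cK\otimes\cN$ is {\em adapted} if for all $p$ and $b$ the image of $F_p\cap G_b$ in $gr^G_b$ is $F_{p-b}\cM_S\otimes_{\cO_S}gr^F_b\cN$.
\end{defi}

In this case
\begin{equation}\label{grgr}
gr^G_bgr^F_p(\cK\otimes\cN)\simeq gr^F_{p-b}\cM_S\otimes_{\cO_S}gr^F_b\cN\:.
\end{equation}

\begin{lem}\label{coh}
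Let $(\cC,F)$ be a strict complex of such filtered modules. Suppose $\cK\otimes\cC$ has a filtration $F$ by subcomplexes which is adapted in every degree. Then the induced filtration on $\cH^k(\cK\otimes\cC)=\cK\otimes\cH^k\cC$ is adapted.
\end{lem}
\begin{proof}
The differential $d$ is strict for $G$, by exactness of $\cK\otimes(-)$. The differential $gr^Gd=1\otimes gr^Fd$ is strict for $F$, because all $\cM_S/F_a\cM_S$ are flat. Together these give, for local sections:
\begin{enumerate}
\item[$(*)$] If $x\in F_p\cap G_b$ lies in $im(d)+G_{b-1}$, then $x-dz\in G_{b-1}$ for some $z\in F_p\cap G_b$.
\end{enumerate}
A class in $F_p\cH^k\cap G_b\cH^k$ is represented by a cycle in $F_p\cap(im(d)+G_b)$. By repeated use of $(*)$ it is represented by a cycle in $F_p\cap G_b$. So its symbol comes from a cycle of $F_{p-b}\cM_S\otimes gr^F_b\cC$.

Conversely such a cycle lifts to some $x\in F_p\cap G_b$ with $dx\in F_p\cap G_{b-1}$. As $G$ is bounded below, repeated use of $(*)$ gives $dx=dz$ with $z\in F_p\cap G_{b-1}$. So $x-z$ is a cycle with the same symbol. It remains to note that
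$$\cH^k(F_{p-b}\cM_S\otimes gr^F_b\cC)=F_{p-b}\cM_S\otimes gr^F_b\cH^k\cC$$
by flatness and strictness.
\end{proof}

\begin{prop}\label{adapt}
For every $N\in MHM(S)$, with filtered $\cD_Q$-module $(\cN,F)$, the Hodge filtration of $K\otimes f^*N$ on $\cK\otimes\cN$ is adapted.
\end{prop}
\begin{proof}
The question is local, so let $Q$ be affine. Call $N$ {\em good} if the assertion holds for it.

We first show that $H^k\pi_*N'$ is good if $\pi:T\to S$ is projective, $T$ is smooth and $N'\in MHM(T)$. Factor $T\to Q$ as a closed embedding $\iota:T\to\bb{P}^r\times Q$ followed by the projection. By lemma \ref{smooth}(3), the Hodge module $K_T\otimes f_T^*N'$ has the convolution filtration on $\cM_T\otimes\cN'$. This filtration is adapted, since
$$F_{p-b}\cM_T\otimes F_b\cN'\subset F_p\subset F_{p-b}\cM_T\otimes\cN'+G_{b-1}$$
and $\cM_T/F_{p-b}\cM_T$ is flat.

The projection formula identifies $\iota_+(\cM_T\otimes\cN')$ with $\cK\otimes\iota_+\cN'$. By the Leibniz rule, a vector field $\partial$ on $\bb{P}^r\times Q$ maps $G_b$ into $G_{b+1}$ and acts as $1\otimes\partial$ on $gr^G$. Therefore $G$ is obtained from the filtration $G$ of $\cM_T\otimes\cN'$ by the same formula (h3) as $F$. So the Hodge filtration of $\cK\otimes\iota_+\cN'$ is adapted.

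Let $\cC$ be the \v{C}ech complex of $DR_{\bb{P}^r\times Q/Q}(\iota_+\cN')$ for the standard covering of $\bb{P}^r$. It is strict by (h3). The corresponding complex for $\cK\otimes\iota_+\cN'$ is $\cK\otimes\cC$, and its filtration is adapted in every degree. By (h3) it induces the Hodge filtration of
$$H^k\pi_{X*}(K_T\otimes f_T^*N')=K\otimes f^*H^k\pi_*N'\:.$$
So lemma \ref{coh} shows that $H^k\pi_*N'$ is good.

For general $N$ we use noetherian induction on its support $W$. Choose a function $u$ such that $W^\circ=W\cap\{u\neq0\}$ is smooth and non-empty. Beilinson's gluing construction \cite{Be} presents $N$ as the middle cohomology of a complex
$$\psi'\to\Xi_u(N|W^\circ)\oplus\phi\to\psi\:,$$
where $\Xi_u$ is the maximal extension and $\psi',\phi,\psi$ are supported on $W\cap\{u=0\}$. The construction uses only the two extensions across $\{u=0\}$ and the unipotent variations on $\bb{G}_m$. So it applies to mixed Hodge modules, and $\Xi_u$ commutes with proper direct images. Take a resolution $\pi$ of the closure of $W^\circ$ which is an isomorphism over $W^\circ$. Then $\Xi_u(N|W^\circ)=\pi_*\Xi_{u\circ\pi}(N|W^\circ)$ is good by the first part. The other terms are good by induction. The complex is strict by (h2), so $N$ is good by lemma \ref{coh}.
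\end{proof}

Now let $S\to Z$ be a morphism of seminormal varieties, $K$ a family on $X\to S$ and $L$ a family on $S\to Z$. Then $K\otimes f^*L$ is a family over $Z$, by lemma \ref{exch} and t-exactness on the fibers. As the manifold $Q\supset S$ we take the ambient manifold on which the complex ${\mathcal L}$ attached to $L$ is defined. By (\ref{tens}) the complex attached to $K\otimes f^*L$ is $\cK\otimes^L_{\cO_Q}{\mathcal L}$. With $\cN:=\cM_Z(L)$ this gives
$$\cM_Z(K\otimes f^*L)=\cK\otimes\cN\:.$$

\begin{prop}\label{prod}
The flat Hodge filtration of $\cM_Z(K\otimes f^*L)$ is adapted.
\end{prop}
\begin{proof}
The filtration $G$ commutes with restriction to the fiber over $z\in Z$. On this fiber $F$ is adapted, by proposition \ref{adapt} for the base $(S_z)_{red}$. Fix $p$. We show by descending induction on $b$ that $F_p\cap G_b$ is flat over $Z$ and commutes with restriction to fibers. For large $b$ it equals the coherent sheaf $F_p$, so this holds.

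Assume it for $b$, and put $\cE=F_{p-b}\cM_S\otimes_{\cO_S}gr^F_b\cN$. This sheaf is coherent and flat over $Z$, and $gr^G_b/\cE$ has a filtration with coherent $Z$-flat graded pieces. On each fiber, $F_p\cap G_b\to gr^G_b$ has image the fiber of $\cE$. So the map lands in $\cE$ by (f1), and is onto $\cE$ by Nakayama's lemma. This is the required equality for $b$. Since $\cE$ is flat, the kernel $F_p\cap G_{b-1}$ is again flat and commutes with restriction to fibers.
\end{proof}

\section{Bivariant classes for mixed Hodge modules}
The operations on $\bb{M}$ are induced by $g^*$, $h_*$ and $K\otimes f^*L$. They are well defined by lemma \ref{exch}. The bivariant axioms are proper base change and the projection formula.

On $\bb{K}$, pullback and product are induced by exact operations on flat sheaves. Let $h:X\to Y$ be proper over $S$, hence projective. Call a coherent $S$-flat sheaf $\cF$ {\em acyclic} if $R^ih_*\cF=0$ for $i>0$. Its \v{C}ech complex then shows that $h_*\cF$ is flat and commutes with base change. Every flat $\cF$ embeds with flat cokernel into an acyclic $\cF(m)^{\oplus r}$, and iteration gives a finite acyclic resolution. So by the resolution theorem $\bb{K}(X\to S)$ can be computed with acyclic sheaves. This defines $h_*$, and the bivariant axioms follow as before. Bounded complexes can be resolved in the same way. Hence for a bounded complex $\cF^\bullet$ of coherent flat sheaves,
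\begin{equation}\label{Kpush}
h_*[\cF^\bullet]=\sum_j(-1)^j[R^jh_*\cF^\bullet]\quad\text{if all $R^jh_*\cF^\bullet$ are flat over $S$.}
\end{equation}
Here we use that a bounded complex of flat sheaves with flat cohomology has flat cycles and boundaries.

\begin{defi}
For a family $K$ over a seminormal variety $S$ put
$$MHC_y(K/S):=\sum_p\,[gr^F_{-p}DR_{U/S}(\cM_S)]\cdot(-y)^p\:.$$
For a locally acyclic complex put $MHC_y(K/S):=\sum_j(-1)^jMHC_y(K^j/S)$.
\end{defi}

The first sum is finite. Indeed, over a resolution $T$ of $S$ the complex $gr^FDR$ is the Koszul complex of a finitely generated graded module, by lemma \ref{smooth}. So $gr^F_aDR$ is exact over $T$ for almost all $a$, and then over $S$ by (f3). Expanding the terms gives, as a Laurent series in $y^{-1}$,
\begin{equation}\label{series}
MHC_y(K/S)=(-1)^n\Lambda_y(\Omega^1_P)\cdot\sum_p\,[gr^F_p\cM_S]\cdot(-y)^{-p}\:.
\end{equation}

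\begin{proof}[Proof of theorem \ref{main}]
Fix a frame. The modules $\cM_S(K^j)=\cH^j(\cK\otimes^L\cO_S)$ and their filtrations depend only on $K$. A distinguished triangle gives a long exact sequence of these modules. Its maps are filtered by (f1), and $gr^F_p$ of the sequence is exact by (h2) and (f3). So we get a homomorphism on $\bb{M}(X\to S)$. By lemma \ref{trunc} it suffices to check the remaining assertions for families.

In the situation of proposition \ref{push}, equation (\ref{Kpush}) gives
$$h_*\sum_a\,[gr^F_aDR_{U/V}(\cM_S(K))](-y)^{-a}=\sum_{j,a}(-1)^j[gr^F_a\cM_S(L^j)](-y)^{-a}\:.$$
Multiply by $(-1)^m\Lambda_y(\Omega^1_{V/S})$, with $m$ the relative dimension of $V$. By (\ref{series}) this is (2), for the frames $U$ and $V$. For $h=id$ it shows that the class is unchanged when a frame is enlarged by a factor $P'$. It is also unchanged when $U$ is shrunk around $X$. Comparing two frames with the diagonal embedding, we see that the class is independent of the frame. So (2) holds in general.

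Property (1) is the last assertion of theorem \ref{flat}. By proposition \ref{prod} and (\ref{grgr}),
$$[gr^F_p\cM_Z(K\otimes f^*L)]=\sum_{a+b=p}[gr^F_a\cM_S(K)]\bullet[gr^F_b\cM_Z(L)]$$
in $\bb{K}(X\to Z)$. Together with (\ref{series}) this gives (3).

Over a point our definition is that of \cite{BSY}. Finally let $f$ be smooth of relative dimension $e$, and $K=\bb{Q}^H_X[e]$. Let $\nu$ be the normal bundle of $X\subset U$, of rank $c=n-e$. Since $f^*\omega_S$ is $\omega_X[-2e]$ up to a Tate twist, we have $\cK=R\Gamma_X(\cO_{\tilde U})[c]$ and $\cM_S=\cH^c_X(\cO_U)$. Let $F_p$ be the subsheaf annihilated by the $(p-c+1)$-th power of the ideal of $X$, with $F_p=0$ for $p<c$. Its graded pieces are $\det\nu\otimes Sym^{p-c}\nu$, and by (h3) it is the flat Hodge filtration. The Koszul relation gives
$$\sum_p\,[gr^F_p\cM_S](-y)^{-p}=(-y)^{-c}[\det\nu]\cdot\Lambda_{1/y}(\nu)^{-1}=(-1)^c\Lambda_y(\nu^*)^{-1}\:.$$
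So (\ref{series}) equals $(-1)^e\Lambda_y(\Omega^1_{X/S})$, which proves (4).
\end{proof}

\section{Chern classes and Du Bois singularities}
The value at $y=-1$ is governed by characteristic cycles. Over a point this goes back to Sabbah \cite{Sab} and Ginsburg \cite{Gi}. We use a relative form of the $\bb{C}^*$-equivariant description found in \cite{AMSS}.

\begin{proof}[Proof of corollary \ref{hom}]
In a frame one has $\bb{H}^k(X\to S)=H^{k+2n}_X(U)$ and $\tau=td(T_P)\cdot ch^U_X$, with $ch^U_X$ the localized Chern character. By \cite[part II]{FM}, $\tau$ commutes with products and push down. On flat sheaves it commutes with every base change, by this formula. Seminormalization is a functorial finite homeomorphism, so it changes neither $\bb{M}$ nor $\bb{H}^*$. It commutes with fiber products up to a finite homeomorphism, to which theorem \ref{main}(2) applies. Hence theorem \ref{main} gives a Grothendieck transformation once $1+y$ is inverted.

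Let $K$ be a family over a seminormal $S$, and $E=T^*(U/S)$. Then $\cG=gr^F\cM_S$ is a $\bb{C}^*$-equivariant sheaf on $E$. It is coherent, because $gr^F_aDR$ is exact for large $a$. It is perfect, because it is flat over $S$ and $E\to S$ is smooth. The fibers of its support are the $SS(K_s)$.

Let $\Lambda\subset E|X$ be any closed conic subset containing this support such that $\kappa:\Lambda\to S$ has fibers of dimension $\leq n$. Then
$$H^k_\Lambda(E)=Hom(R\kappa_!\bb{Q}_\Lambda,\bb{Q}_S[k-4n])\:,$$
and $R\kappa_!\bb{Q}_\Lambda$ lies in degrees $\leq2n$. So this group vanishes for $k<2n$. For $k=2n$ it is $Hom(R^{2n}\kappa_!\bb{Q}_\Lambda,\bb{Q}_S)$, so that a class is determined by its restrictions to the fibers. By the Leray spectral sequence the equivariant groups agree with these for $k\leq2n$. Therefore the equivariant class $ch^E_\Lambda(\cG)$ begins in degree $2n$. Its leading term is determined by the cycles of the sheaves $\cG_s$, that is, by the characteristic cycles of the $K_s$.

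Let $\sigma:U\to E$ be the zero section. The part of weight $a+n$ of $L\sigma^*\cG$ is $(\Omega^n_P)^{-1}\otimes gr^F_aDR_{U/S}(\cM_S)$. Choose $u\in H^2_{\bb{C}^*}(pt)$ such that weight $p$ has Chern character $e^{-pu}$. Then
$$\tau(MHC_y(K/S))|_{y=-e^u}=e^{nu}\,ch(\Omega^n_P)\,td(T_P)\cdot\sigma^*ch^E_\Lambda(\cG)\:.$$
All terms on the right have total degree $\geq2n$. So for $i\leq0$ the component in $\bb{H}^{2i}$ is divisible by $u^{-i}$, or equivalently by $(1+y)^{-i}$. Thus $MHT_y$ has no pole at $y=-1$, and its value there is the leading term of $\sigma^*ch^E_\Lambda(\cG)$ at $u=-1$.

For an integral combination of families, choose one $\Lambda$ for all of them. The leading term is then determined by the characteristic cycles on the fibers, and these depend only on the constructible function \cite[chap.IX]{KS}. The identification over a point is \cite[prop.5.21]{Sch2}.
\end{proof}

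For the value at $y=0$, call $N\in D^bMHM(Y)$ {\em effective} if $gr^F_aDR(N)$ is acyclic for all $a>0$. By \cite{Sa3} the complex $\bb{Q}^H_Y$ is effective, and $gr^F_0DR(\bb{Q}^H_Y)\simeq\DB_Y$ compatibly with restriction to points. Moreover $\DB_Y$ lies in degrees $\geq0$, and $\cH^0\DB_Y$ is the structure sheaf of the seminormalization. So the seminormalization is Du Bois exactly when $\DB_Y$ lies in degree zero.

The cohomology modules of an effective complex are effective. Indeed, $gr^F_aDR(N)$ is Grothendieck dual to $gr^F_{-a}DR(\bb{D}N)$ by \cite[\S2.4]{Sa1}. In an ambient manifold of dimension $m$, effectivity therefore says that $gr^F_p$ of the complex underlying $\bb{D}N$ is acyclic for $p<m$. By strictness this condition passes to cohomology.

\begin{proof}[Proof of theorem \ref{DB}]
Let $K$ be a family with effective fibers, and put
$$\cE(K):=gr^F_0DR_{U/S}(\cM_S)\:.$$
This is a bounded complex of coherent $S$-flat $\cO_X$-modules. For $a>0$ the complex $gr^F_aDR_{U/S}(\cM_S)$ is exact by (f3). For $N\in MHM(S)$, filter $gr^F_0DR(\cK\otimes\cN)$ by $G$, shifted by the form degree along $Q$. By proposition \ref{adapt} the graded pieces are
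$$gr^F_{-b}DR_{U/S}(\cM_S)\otimes_{\cO_S}gr^F_bDR(\cN)\:.$$

This filtration is functorial in $N$, so it extends to complexes $N$. Here we use that $K\otimes f^*(-)$ can be computed term by term. In Saito's construction it is an exterior product followed by a \v{C}ech complex \cite[\S4.4]{Sa2}, hence a bounded complex of exact functors. By t-exactness that complex has cohomology only in degree zero. If $N$ is effective, only $b=0$ contributes. We get a natural isomorphism in $D^b_{coh}(X)$:
\begin{equation}\label{low}
gr^F_0DR(K\otimes f^*N)\simeq\cE(K)\otimes_{\cO_S}gr^F_0DR(N)\:.
\end{equation}
The families $K^j$ attached to $\bb{Q}^H_X$ have effective fibers. Taking $N=\bb{Q}^H_S$, we see that $\DB_X$ is a successive extension of the complexes
\begin{equation}\label{ext}
\cE(K^j)[-j]\otimes_{\cO_S}\DB_S\:.
\end{equation}

Suppose $X$ is Du Bois, and let $s\in S$. Choose a smooth point $x$ of the reduced fiber, of local dimension $e$. At $x$ the fiber of $\cE(K^j)[-j]$ is exact for $j\neq e$, and for $j=e$ it is quasi-isomorphic to the structure sheaf of the reduced fiber. By the local forms of (f2) and (f3), the stalk $\cE(K^j)_x[-j]$ is exact for $j\neq e$. For $j=e$ it is quasi-isomorphic to a faithfully flat $\cO_{S,s}$-module $E$. So $E\otimes(\DB_S)_s\simeq(\DB_X)_x$ lies in degree zero. Hence $S$ is Du Bois.

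For both directions of the theorem we may now assume that $S$ is Du Bois. For $K\in D^bMHM(X)$, restriction to the fiber gives by adjunction a natural map
$$gr^F_0DR(K)\otimes^L_{\cO_S}\bb{C}(s)\to gr^F_0DR(K_s)$$
on $U_s$. Let $K$ be a family with effective fibers, and apply (\ref{low}) to $\bb{Q}^H_S\to\bb{Q}^H_s$. The restriction map becomes $\cE(K)\to\cE(K)\otimes\bb{C}(s)=gr^F_0DR(K_s)$, so its adjoint is an isomorphism. This property is stable under extensions, and therefore
$$\DB_X\otimes^L_{\cO_S}\bb{C}(s)\simeq\DB_{X_s}\quad\text{for all $s\in S$.}$$

If the seminormalized fibers are Du Bois, all derived fibers of $\DB_X$ lie in degree zero. Then $\DB_X$ is a flat sheaf, so $X$ is Du Bois. Conversely let $\DB_X=\cO_X$. The left side lies in degrees $\leq0$ and the right side in degrees $\geq0$. So $f$ is flat and $\cO_{X_s}\simeq\DB_{X_s}$. Thus the structure sheaf of the seminormalization of $X_s$ is a free $\cO_{X_s}$-module of rank one, hence equal to $\cO_{X_s}$. So $X_s$ is reduced and Du Bois.

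Finally, by effectivity $MHC_y(\bb{Q}^H_X/S)$ is a polynomial in $y$ with constant term $\sum_j(-1)^j[\cE(K^j)]$. By (\ref{ext}) its image in $K_{alg}(X\to S)$ is $[\DB_X]=[\cO_X]$.
\end{proof}

\end{document}
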